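\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\su}{\mathsf u}
\newcommand{\sfp}{\mathsf p}

\title{\bf Stochastic Porous Media and Fast Diffusion Equations with White Noise in the Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the limit of stochastic porous media and fast diffusion equations on the two-dimensional torus as the noise becomes white in space and time. If the noise is attenuated logarithmically, the limit is a deterministic nonlinear diffusion with Gaussian fluctuations. Its nonlinearity is obtained from the original one by a logarithmic diffusion flow. As an application, for noise of fixed strength with frequency cutoff $N$ and a nonlinearity growing like a power $m>0$, we prove convergence to the Edwards--Wilkinson equation, with an effective diffusivity asymptotic to an identified constant times $(\log N)^{(m-1)/(m+1)}$.
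\end{abstract}

\section{Introduction}

This paper determines what becomes of the equation
\begin{equation}\label{1.1}
\dd u_t=\Delta\Psi(u_t)\,\dd t+\dd W_t
\end{equation}
on the two-dimensional torus when $W$ is a cylindrical Brownian motion on $L^2$. Here $\Psi$ is nondecreasing and grows like a power $m>0$. One may think of
\[
\Psi(u)=\sum_i\alpha_i\operatorname{sign}(u)|u|^{r_i},\qquad \alpha_i,r_i>0,\quad m=\max_ir_i .
\]
Then $m>1$ is the porous medium regime and $m<1$ is the fast diffusion regime.

Ren, R\"ockner and Wang \cite{RRW}, extending \cite{KR}, solved such equations in the Green space of the underlying operator, which for the Laplacian is $H^{-1}$. They require the noise to be Hilbert--Schmidt in that space. For white noise this holds only in dimension one; see \cite{DGG} for multiplicative white noise in that case. In dimension two the Hilbert--Schmidt norm diverges logarithmically. Moreover, \eqref{1.1} is then invariant under parabolic scaling, so it is also outside the theories of subcritical singular equations \cite{H,OW}.

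In physics, \eqref{1.1} was proposed as a model of self-organized criticality \cite{DG} and of surface growth \cite{P}. Antonov and Vasil'ev \cite{AV} observed that in dimension two all Taylor coefficients of $\Psi$ have to be renormalized together. The one-loop counterterm is proportional to $\Psi''/\Psi'$, see \cite[(39)]{ABGK} and the functional renormalization group analysis in \cite{B}. These formal computations point to the flow
\begin{equation}\label{1.2}
\partial_s\Phi_s=\frac{\Phi_s''}{2\Phi_s'},
\end{equation}
under which $a=\Phi'$ solves the logarithmic diffusion equation $\partial_sa=\frac12(\log a)''$.

We prove that this flow governs \eqref{1.1} exactly in the limit, even though the equation is degenerate or singular. Cut off the noise at frequency $N$. If it is also multiplied by $(4\pi/\log N)^{1/2}$, the solution converges to that of $\partial_t\bar U=\Delta\Phi_1(\bar U)$, and the fluctuations converge to the solution of the linearized equation driven by white noise (Theorem~\ref{T-main}). If the noise has \emph{fixed} strength and $u^N_0=0$, then
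\[
\sqrt{\nu_N}\,u^N_{t/\nu_N}\Longrightarrow \Xi_t,\qquad \dd\Xi=\Delta\Xi\,\dd t+\dd W,\qquad
\nu_N=\nu\Bigl(\frac{\log N}{4\pi}\Bigr)^{\frac{m-1}{m+1}}
\]
(Theorem~\ref{T-fixed}). The constant $\nu$ is the slope at $0$ of a self-similar profile of \eqref{1.2}, and it depends only on the leading behaviour of $\Psi$ at infinity. Thus the porous medium equation is logarithmically superdiffusive and the fast diffusion equation is logarithmically subdiffusive. No smallness assumption is made.

We know of no earlier rigorous limit theorem for \eqref{1.1} in dimension two. The closest results concern other critical equations. Dunlap and Gu \cite{DuGu} described the semilinear heat equation with attenuated multiplicative noise by a diffusion in the logarithmic scale variable. At fixed coupling, Cannizzaro, Moulard and Toninelli \cite{CMT} proved a superdiffusive central limit theorem for the stochastic Burgers equation; see also \cite{CKM}. Their analysis rests on a Gaussian invariant measure, whereas no explicit invariant measure is known for \eqref{1.1}.

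Our approach is variational. We construct an approximate solution one frequency band at a time and compare it with the true solution in $H^{-1}$, using only monotonicity. Scale-by-scale constructions of correctors were used for linear equations in \cite{ABK,CMOW}. Freezing the diffusivity and then inserting a slowly varying value for it is an idea from \cite{OW}. The difficulty here is that the error must be smaller than the fluctuations. This requires second-order correctors, and an estimate showing that the approximate solution is rarely near the point where $\Psi$ degenerates. Fast diffusion is treated by exchanging the roles of $u$ and $\Psi(u)$, which leaves \eqref{1.2} invariant.

The general result is proved in Section~\ref{S2} and applied to \eqref{1.1} in Section~\ref{S3}. The estimates on the flow \eqref{1.2} are proved in the Appendix.

\section{Monotone equations with attenuated white noise}\label{S2}

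Let $\T=(\R/2\pi\mathbb Z)^2$ and $e_k=(2\pi)^{-1}e^{ik\cdot x}$ for $k\in\mathbb Z^2$. Let $H=H^{-1}(\T)$, with
$\|v\|_H^2=\sum_k(1\vee|k|)^{-2}|\langle v,e_k\rangle|^2$.
Let $W$ be a cylindrical Brownian motion on real $L^2(\T)$, and let $W^N$ be its projection onto the frequencies $|k|\le N$. Fix $T>0$ and $U_0\in C^\infty(\T)$, and put
\[
\La:=\log N,\qquad \theta:=(4\pi/\La)^{1/2}.
\]
We consider
\begin{equation}\label{eq}
\dd U^N_t=\Delta\Psi_N(U^N_t)\,\dd t+\theta\,\dd W^N_t,\qquad U^N_0=U_0,
\end{equation}
under the following assumptions.
\begin{enumerate}
\item[\bf(A1)] Each $\Psi_N:\R\to\R$ is continuous and nondecreasing. There are constants $m,C_0,C_1,\ldots>0$, independent of $N$, such that $\Psi_N$ is smooth on $\{|u|\ge C_0\La^{-1/(m+1)}\}$ and satisfies there, for all $k\ge0$,
\[
u\Psi_N(u)\ge C_0^{-1}|u|^{m+1},\quad \Psi_N'(u)\ge C_0^{-1}|u|^{m-1},\quad |\Psi_N^{(k)}(u)|\le C_k|u|^{m-k}.
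\]
\item[\bf(A2)] $\Psi_N$ converges pointwise to a function $\Psi_\infty$.
\end{enumerate}
For instance, $\Psi_N(u)=\operatorname{sign}(u)|u|^m$ is allowed. Note that $\Psi_\infty$ is a homeomorphism of $\R$.

The spatial mean $\bar u_t$ of $U^N_t$ is that of $U_0+\theta W^N_t$. Let $V$ be the space of mean-zero functions in $L^{m+1}(\T)$, which embeds densely in the mean-zero part of $H$. The operator $v\mapsto\Delta\Psi_N(v+\bar u_t)$ from $V$ to $V^*$ is hemicontinuous, monotone, coercive and of growth order $m$. Hence, by \cite[Theorem 2.1]{RRW}, \eqref{eq} has a unique continuous $H$-valued solution in $L^{m+1}([0,T]\times\T\times\Omega)$.

\paragraph{Definition 2.1.} A \emph{flow} starting at $\Psi_\infty$ is a continuous function $(s,y)\mapsto\Phi_s(y)$ on $[0,1]\times\R$ such that $\Phi_0=\Psi_\infty$; for $s>0$ it is smooth, has $\Phi_s'>0$ and solves \eqref{1.2}; and $\Phi_s(y)-\Psi_\infty(y)\to0$ as $|y|\to\infty$, uniformly in $s$.

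\begin{thm}\label{T-main}
Assume {\bf(A1)} and {\bf(A2)}. There is a unique flow $\Phi$ starting at $\Psi_\infty$. Put $f:=\Phi_1$, and let $\bar U$ and $\Xi$ be the classical and the mild solution, respectively, of
\[
\partial_t\bar U=\Delta f(\bar U),\quad\bar U_0=U_0;\qquad
\dd\Xi=\Delta\bigl(f'(\bar U)\,\Xi\bigr)\dd t+\dd W,\quad\Xi_0=0 .
\]
Then, as $N\to\infty$,
\[
\sup_{t\le T}\E\|U^N_t-\bar U_t\|_H^2\to0,\qquad
\sup_{t\le T}\E\bigl\|\theta^{-1}(U^N_t-\E U^N_t)-\Xi_t\bigr\|_H^2\to0 .
\]
\end{thm}

The pointwise values of $U^N$ remain random in the limit. We write $z=(t,x)$ for points of $[0,T]\times\T$.

\begin{prp}\label{P-local}
Assume {\bf(A1)} and {\bf(A2)}. Let $\beta$ be a real Brownian motion, and let $\mathsf X^u$ solve
$\dd\mathsf X_\tau=\Phi_{1-\tau}'(\mathsf X_\tau)^{-1/2}\dd\beta_\tau$ for $\tau<1$, with $\mathsf X_0=u$. Then $\mathsf X^u_1:=\lim_{\tau\uparrow1}\mathsf X^u_\tau$ exists, and for every bounded continuous $F$,
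\[
\E\int_{[0,T]\times\T}F(z,U^N(z))\,\dd z\to\int_{[0,T]\times\T}\E F\bigl(z,\mathsf X_1^{\bar U(z)}\bigr)\,\dd z .
\]
\end{prp}

To prove these results we first set up a notation that covers both regimes. We call $m\ge1$ \emph{Case I} and $m<1$ \emph{Case II}. For a pair $(a,b)$, let $(a,b)^\circ$ be $(a,b)$ in Case I and $(b,a)$ in Case II. Put
\[
q:=\max\{m,1/m\},\qquad \Gamma_N:=\{(u,\Psi_N(u))^\circ:u\in\R\}.
\]
Let $\kappa\in(0,\frac14]$, to be fixed in Lemma~\ref{L-res}, and set
\[
\delta:=\La^{\frac{\kappa-1}{q+1}},\qquad\sigma(s):=s+\delta^{q+1},\qquad r(s,y):=|y|+\sigma(s)^{\frac1{q+1}} .
\]
Throughout, $N$ is large and constants do not depend on $N$. The next lemma is proved in the Appendix.

\begin{lem}\label{L-flow}
There is a smooth solution $\psi=\psi^N$ of $\partial_s\psi=\psi''/(2\psi')$ on $[0,2]\times\R$ such that
\begin{gather}
\psi'\ge c\,r^{q-1},\qquad|\partial_s^i\partial_y^k\psi|\le C_{i,k}\,r^{q-k-i(q+1)}\quad(i,k\ge0),\label{symb}\\
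|w-\psi(0,y)|\le C\delta^q1_{\{|y|\le\delta\}}\qquad\text{for }(y,w)\in\Gamma_N,\label{graph}
\end{gather}
with positive constants independent of $\kappa$. There is a unique flow $\Phi$ starting at $\Psi_\infty$. As $N\to\infty$, $\psi^N(s,\cdot)$ converges to $\Phi_s$ in Case I and to $\Phi_s^{-1}$ in Case II, locally uniformly on $[0,1]\times\R$ and in $C^\infty_{\rm loc}((0,1]\times\R)$.
\end{lem}

Let $f_N$ be $\psi^N(1,\cdot)$ in Case I and its inverse in Case II. Then $f_N\to f$ in $C^\infty_{\rm loc}$. Let $\bar U^N$ solve $\partial_t\bar U^N=\Delta f_N(\bar U^N)$ with initial value $U_0$. By the maximum principle these equations are uniformly parabolic, so $\bar U^N\to\bar U$ in $C^\infty([0,T]\times\T)$.

Next we split the noise into bands. Let $\mu:=\La^B$, where $B$ is a large constant. Choose $n\le\La$ and $M\in[\mu^{20},\mu^{40}]$ such that
\[
K_j:=\mu^3M^j\quad(0\le j\le n)\qquad\text{satisfies }K_n=N .
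\]
Let $W_0$ be the projection of $W$ onto $|k|\le K_0$. For $j\ge1$ let $W_j$ be its projection onto $K_{j-1}<|k|\le K_j$, extended to a two-sided Brownian motion. The $W_j$ are independent. We write $\E_j$ for the conditional expectation given the whole paths of $W_0,\dots,W_j$, and $\E_{-1}:=\E$. Put
\[
h:=\frac{\log M}\La,\qquad h_j:=\frac{\theta^2}{8\pi^2}\sum_{K_{j-1}<|k|\le K_j}|k|^{-2},\qquad s_j:=\sum_{i>j}h_i .
\]
Since $\sum_{K<|k|\le K'}|k|^{-2}=2\pi\log(K'/K)+O(1/K)$, we have $h_j\asymp h$, $s_n=0$ and $s_0=1+O(h)$. Write $\psi_j:=\psi(s_j,\cdot)$ and $\sigma_j:=\sigma(s_j)$. Then
\begin{equation}\label{small}
h/\sigma_j\le\La^{-\kappa}\log M,\qquad \sigma_{j-1}\asymp\sigma_j .
\end{equation}

Let $\|\cdot\|_p$ be the norm of $L^p(\Omega)$. For random variables $\xi$ and $\omega>0$ we write $\xi\prec\omega$, or $\xi=O_\prec(\omega)$, if
\[
\|\xi/\omega\|_p\le C_{p,\eta}\La^\eta\qquad\text{for all }p<\infty,\ \eta>0,
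\]
uniformly in $j$ and $z$. For example, $h\prec\La^{-1}$. The letter $a$ denotes exponents that depend only on $q$. We call $\xi$ \emph{negligible}, and write $\xi\approx0$, if $\xi\prec\La^a/\mu$. Only finitely many exponents $a$ occur, and we fix $B$ so large that all negligible quantities below are $O_\prec(\La^{-2q-3})$. Finally, $|z-z'|:=|t-t'|^{1/2}+|x-x'|$.

We now define the contribution of one band when the coarser scales are frozen at a value $y$. For $b>0$ put
\[
\begin{array}{lll}
\mathscr L_b:=\partial_t-b\Delta,&\mathscr M_b:=\Delta\mathscr L_b^{-1}&\text{in Case I},\\[2pt]
\mathscr L_b:=b\partial_t-\Delta,&\mathscr M_b:=-\partial_t\mathscr L_b^{-1}=-b^{-1}(1+\Delta\mathscr L_b^{-1})&\text{in Case II}.
\end{array}
\]
Here $\mathscr L_b^{-1}$ gives the stationary solution on $\R\times\T$. It is applied only to fields with finitely many Fourier modes, none of them the zero mode, and is defined pathwise for all $b$ at once. In both cases $\mathscr M_b$ is a space-time Fourier multiplier bounded by $1/b$, and $\partial_b\mathscr M_b=\mathscr M_b^2$. For $i\ge1$, the Ornstein--Uhlenbeck field $X_i^b:=\theta\mathscr L_b^{-1}\dot W_i$ satisfies
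\begin{equation}\label{OU}
\E X_i^b(z)^2=h_i/b,\qquad\partial_bX_i^b=\mathscr M_bX_i^b .
\end{equation}
We also put $X_0^b:=0$.

Fix $1\le j\le n$ and $|y|\le\La$. Let $\Pi_j$ be the projection onto the frequencies $|k|>K_{j-1}/\mu$, and define
\begin{equation}\label{block}
\begin{gathered}
b:=\psi_j'(y),\quad r:=r(s_j,y),\quad\eps:=h/r^{q+1},\quad X:=X_j^b,\quad\check X:=X^b_{j-1},\\
\zeta:=\psi_j''(y)\,\Pi_j\bigl(\check XX+\tfrac12X^2\bigr),\qquad S:=\mathscr M_b\zeta,\\
G^y:=X+S,\qquad J^y:=bG^y+\zeta,\qquad(\su^y,\sfp^y):=(G^y,J^y)^\circ,\qquad\pi^y:=\Delta^{-1}\su^y .
\end{gathered}
\end{equation}
In Case I we have $\partial_tG^y-\Delta J^y=\mathscr L_bG^y-\Delta\zeta=\theta\dot W_j$. In Case II we have $\partial_tJ^y-\Delta G^y=\mathscr L_bG^y+\partial_t\zeta=\theta\dot W_j$. So in both cases
\begin{equation}\label{pot}
\partial_t\pi^y=\sfp^y+\theta\Delta^{-1}\dot W_j .
\end{equation}
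These fields depend only on $W_{j-1}$ and $W_j$. They are centred under $\E_{j-1}$, because $\Pi_j$ annihilates the constant $\E X^2$.

\begin{lem}\label{L-block}
Uniformly in $j$ and in $|y|,|y'|\le\La$, the following hold for every $p<\infty$.
\begin{enumerate}
\item[(i)] $\|X\|_p+\|\check X\|_p\le C_pr\eps^{1/2}$, \ $\|S\|_p\le C_pr\eps$, \ and $\E[XS]=0$.
\item[(ii)] $J^y\approx bG^y+\psi_j''(y)\bigl(\check XX+\frac12X^2-\frac{h_j}{2b}\bigr)$.
\item[(iii)] $\|\pi^y\|_p\le C_p\La^a(\mu/K_{j-1})^2$ \ and \ $\|\nabla\pi^y\|_p\le C_p\La^a\mu/K_{j-1}$.
\item[(iv)] $\|G^y(z)-G^y(z')\|_p\le C_p\La^aK_j|z-z'|$, and
\[
\|G^y(z)-G^{y'}(z)\|_p+\|J^y(z)-J^{y'}(z)\|_p\le C_p\La^a|y-y'| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
All fields involved are stationary in $z$ and lie in the Wiener chaoses of order at most two. So it suffices to take $p=2$. By the spectral representation, a Fourier multiplier bounded by $c$ increases the $L^2(\Omega)$-norm at a point by at most the factor $c$.

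Now (i) follows from \eqref{symb} and \eqref{OU}, since $h/b\asymp r^2\eps$, and since $X$ lies in the first chaos and $S$ in the second. Statement (iii) holds because $\su^y$ contains only frequencies above $K_{j-1}/\mu$.

For (ii), a mode $k$ contributes $v_k=\theta^2/(8\pi^2b|k|^2)$ to the variance of $X$ or $\check X$. The field $(1-\Pi_j)(\check XX+\frac12X^2)$ has mean $h_j/(2b)$. By Wick's formula its variance is at most $C\sum v_kv_l$, summed over $l$ in band $j$ and $|k+l|\le K_{j-1}/\mu$. For each $l$ there are $O(K_{j-1}^2/\mu^2)$ such $k$, and all have $|k|\ge K_{j-1}/2$. The variance is therefore at most $Cb^{-2}\mu^{-2}$.

For (iv), the covariance of the Ornstein--Uhlenbeck modes gives the first bound for $X$ and $\check X$. It passes to products by H\"older's inequality, and to $S$ because $\Pi_j$ and $\mathscr M_b$ commute with shifts. The second bound follows by differentiating \eqref{block} in $y$ and using \eqref{symb}, \eqref{OU} and $\partial_b\mathscr M_b=\mathscr M_b^2$.
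\end{proof}

We assemble the approximate solution. Let $\Xi^N$ solve
\[
\dd\Xi^N=\Delta\bigl(f_N'(\bar U^N)\Xi^N\bigr)\dd t+\dd W_0,\qquad\Xi^N_0=0,
\]
and put
\[
(Y_{-1},P_{-1}):=\bigl(\bar U^N,f_N(\bar U^N)\bigr)^\circ,\qquad(Z_0,Q_0):=\theta\bigl(\Xi^N,f_N'(\bar U^N)\Xi^N\bigr)^\circ .
\]
For $j\ge0$ we set $Y_j:=Y_{j-1}+Z_j$ and $P_j:=P_{j-1}+Q_j$, where $(Z_j,Q_j)$ for $j\ge1$ is defined recursively as follows.

Let $\ell_j:=\mu^2/K_{j-1}$. Choose a smooth partition of unity $(\chi_\alpha)$ on $[0,T]\times\T$ with bounded overlap, such that $\chi_\alpha$ is supported within distance $C\ell_j$ of a point $z_\alpha\in[0,T]\times\T$, and
\[
\ell_j|\nabla\chi_\alpha|+\ell_j^2|\Delta\chi_\alpha|+\ell_j^2|\partial_t\chi_\alpha|\le C .
\]
Write $\hat Y:=(-\La)\vee Y\wedge\La$ and $y_\alpha:=\hat Y_{j-2}(z_\alpha)$. With the fields \eqref{block} of band $j$, put
\[
\su_j:=\Delta\sum_\alpha\chi_\alpha\pi^{y_\alpha},\qquad
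\sfp_j:=\sum_\alpha\bigl(\chi_\alpha\sfp^{y_\alpha}+(\partial_t\chi_\alpha)\pi^{y_\alpha}\bigr),\qquad
(Z_j,Q_j):=(\su_j,\sfp_j)^\circ .
\]
Then $Y_j$ and $P_j$ depend only on $W_0,\dots,W_j$, and $\E_{j-1}Z_j=\E_{j-1}Q_j=0$. By \eqref{pot} and $\sum\chi_\alpha=1$, we have $\partial_t\su_j=\Delta\sfp_j+\theta\dot W_j$. Hence the pair $(\tilde U,\tilde P):=(Y_n,P_n)^\circ$ satisfies, pathwise and exactly,
\begin{equation}\label{approx}
\partial_t\tilde U=\Delta\tilde P+\theta\dot W^N,\qquad\tilde U=\bar U^N+\theta\Xi^N+\sum_{j=1}^n\su_j .
\end{equation}
It remains to show that $(Y_n,P_n)$ is close to $\Gamma_N$.

In the next two lemmas $z$ is fixed, and the quantities \eqref{block} are evaluated at $z$ and at the random parameter
\[
y:=\hat Y_{j-2}(z).
\]
Both $y$ and the $y_\alpha$ are independent of $W_{j-1}$ and $W_j$, so Lemma~\ref{L-block} applies after conditioning on $W_0,\dots,W_{j-2}$. Since $|y|\le\La$, our choice of $B$ makes negligible terms $O_\prec(r\eps^2)$ and $O_\prec(r^q\eps^2)$.

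\begin{lem}\label{L-incr}
We have $\|Y_j\|_p\le C_p$ and
\begin{equation}\label{size}
\|Z_j\|_p\le C_p\,\sigma_j^{\frac1{q+1}}(h/\sigma_j)^{1/2}\qquad(0\le j\le n).
\end{equation}
For $j\ge1$ we have $Z_j\approx G^y$ and $Q_j\approx J^y$. Moreover, $A:=Y_{j-1}-y$ satisfies
\[
A\prec r\eps^{1/2},\qquad\E_{j-2}A\approx0,\qquad\text{and, if }j\ge2,\quad A-\check X\prec r\eps .
\]
\end{lem}

\begin{proof}
(a) We begin with the Gaussian field $\Xi^N$. Let $\mathsf g$ be the fundamental solution of its equation. The Gaussian upper bound gives $\|\mathsf g(t,x;t',\cdot)\|_{L^1}\le C$ and $\|\mathsf g(t,x;t',\cdot)\|^2_{L^2}\le C/(t-t')$. Hence
\[
\E\,\Xi^N(z)^2\le C\int_0^t\min\{K_0^2,(t-t')^{-1}\}\,\dd t'\le C\log K_0 .
\]
So $\|Z_0\|_p\le C_ph^{1/2}$, which is \eqref{size} for $j=0$. The energy estimate in $H^4$ gives $\E\|\Xi^N_t\|_{H^4}^2\le CK_0^{10}$. Since $H^4\subset C^2$, the equation then yields
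\begin{equation}\label{Xi}
\|\Xi^N(z)-\Xi^N(z')\|_p\le C_pK_0^5|z-z'| .
\end{equation}

(b) By Lemma~\ref{L-block}(iii) and the choice of $\ell_j$, all terms of $\su_j$ and $\sfp_j$ containing a derivative of $\chi_\alpha$ are negligible. Thus
\begin{equation}\label{patch}
Z_j\approx\sum_\alpha\chi_\alpha G^{y_\alpha},\qquad Q_j\approx\sum_\alpha\chi_\alpha J^{y_\alpha}\qquad(j\ge1).
\end{equation}
For any parameter, $r\eps^{1/2}=h^{1/2}r^{(1-q)/2}$ is largest when $r=\sigma_j^{1/(q+1)}$. So Lemma~\ref{L-block}(i) gives \eqref{size}. Since $(Y_j)_{j\ge0}$ is a martingale, Burkholder's inequality gives
\[
\|Y_j-Y_0\|_p^2\le C_p\,h\sum_i\sigma_i^{-\frac{q-1}{q+1}}\le C_p .
\]
In particular, $Y_j\approx\hat Y_j$.

(c) Let $|z-z'|\le C\ell_j$. For $1\le i\le j-2$, \eqref{patch} and Lemma~\ref{L-block}(iv) give
\[
Z_i(z)-Z_i(z')\prec\La^a(K_i\ell_j+1/\mu),\qquad\text{where }K_i\ell_j\le\mu^2/M .
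\]
The increment of $Y_{-1}$ is $O(\ell_j)=O(1/\mu)$. If $j\ge2$, the increment of $Z_0$ is negligible by \eqref{Xi}, because $K_0^5\ell_2=\mu^{14}/M$. Summing at most $\La+2$ terms, we get $Y_{j-2}(z)\approx Y_{j-2}(z')$. Hence $y_\alpha\approx y$ whenever $\chi_\alpha(z)\ne0$. Now \eqref{patch} and Lemma~\ref{L-block}(iv) give $Z_j\approx G^y$ and $Q_j\approx J^y$.

(d) By \eqref{small}, \eqref{size} and Chebyshev's inequality, the following holds outside an event whose probability is $O(\La^{-D})$ for every $D$:
\begin{equation}\label{good}
\begin{gathered}
|Y_i|\le\La\ \text{ for } j-4\le i\le j,\text{ and }r(s,y')\asymp r\text{ for all }s\in[s_j,s_{j-2}]\\
\text{and all $y'$ in the convex hull of }Y_{j-4},\dots,Y_j .
\end{gathered}
\end{equation}
Indices outside their range are omitted here. All our quantities and weights, and the reciprocals of the weights, have moments bounded by powers of $\La$. So the exceptional event does not affect estimates of the form $\prec$.

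By (a), (c) and \eqref{good}, we have $Z_i\prec r\eps^{1/2}$ for $j-2\le i\le j$, $i\ge0$. Since $A\approx Z_{j-1}$, the first two claims on $A$ follow.

Let $j\ge2$ and $b':=\psi'_{j-1}(\hat Y_{j-3})$. Applying (c) to band $j-1$ gives $A=X_{j-1}^{b'}+O_\prec(r\eps)$. By \eqref{symb}, $\log(b'/b)\prec\eps^{1/2}$. Both $b$ and $b'$ are independent of $W_{j-1}$, and $\|\partial_bX_{j-1}^b\|_p\le C_ph^{1/2}b^{-3/2}$ by \eqref{OU}. Therefore $X_{j-1}^{b'}-\check X\prec r\eps$.
\end{proof}

\begin{lem}\label{L-res}
Let $R:=\psi_n(Y_n)-P_n$. There is a choice of $\kappa$ such that, for every $C'>0$ and uniformly in $z$,
\[
\E R^2\prec\La^{-2}\delta^{-2},\qquad P(|Y_n|\le C'\delta)\le C\La^{-3\kappa}.
\]
\end{lem}

\begin{proof}
(a) We first derive a discrete It\^o formula. Let $\varphi(s,y)$ be smooth, with
\[
|\partial_s^i\partial_y^k\varphi|\le C\omega\,r^{-k}\tau^{-i}\qquad(k+2i\le4).
\]
Here either $(\omega,\tau)=(r^q,r^{q+1})$, or $(\omega,\tau)=(\sigma^\lambda/r,\sigma)$ for a real constant $\lambda$. Note that $\eps\le h/\tau$. Put $Z:=Z_j$ and
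\[
D_j\varphi:=\varphi(s_j,Y_j)-\varphi(s_{j-1},Y_{j-1}).
\]
Recall that $Y_{j-1}=y+A$ and $s_{j-1}=s_j+h_j$. Taylor's formula at $(s_j,y)$, Lemma~\ref{L-incr} and \eqref{good} give
\begin{equation}\label{taylor}
\begin{split}
D_j\varphi={}&\varphi'Z+\varphi''\bigl(AZ+\tfrac12Z^2\bigr)+\tfrac16\varphi'''\bigl(3A^2Z+3AZ^2+Z^3\bigr)\\
&-h_j\bigl(\partial_s\varphi+A\,\partial_s\varphi'\bigr)+O_\prec\bigl(\omega(h/\tau)^2\bigr).
\end{split}
\end{equation}
We apply $\E_{j-2}$. The terms $Z$, $AZ$ and $A^2Z$ drop out, since $\E_{j-1}Z=0$. Next, $Z=X+S+O_\prec(r\eps^2)$. Under $\E_{j-2}$ the variable $X$ is centred Gaussian, orthogonal to $S$, and independent of $A$. Together with $\E_{j-2}A\approx0$ this gives
\[
\E_{j-2}Z^2=h_j/b+O_\prec(r^2\eps^2),\qquad|\E_{j-2}[AZ^2]|+|\E_{j-2}Z^3|\prec r^3\eps^2 .
\]
Consequently,
\begin{equation}\label{ito}
\E_{j-2}D_j\varphi=h_j\Bigl(\frac{\varphi''}{2\psi'}-\partial_s\varphi\Bigr)(s_j,y)+O_\prec\bigl(\omega(h/\tau)^2\bigr).
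\end{equation}

(b) Write $R=\sum_{j=0}^nR_j$, where $R_0:=\psi_0(Y_0)-P_0$ and $R_j:=D_j\psi-Q_j$ for $j\ge1$. In both cases $P_0=\psi(1,Y_{-1})+\psi'(1,Y_{-1})Z_0$. Since $s_0=1+O(h)$, we get $R_0\prec h$.

For $j\ge1$, Lemmas \ref{L-block}(ii) and \ref{L-incr} and the equation for $\psi$ give
\[
Q_j=\psi'Z+\psi''\bigl(\check XX+\tfrac12X^2\bigr)-h_j\partial_s\psi+O_\prec(r^q\eps^2).
\]
Subtracting this from \eqref{taylor} with $\varphi=\psi$, we find
\[
R_j=\psi''\bigl(AZ-\check XX+\tfrac12(Z^2-X^2)\bigr)+O_\prec(r^q\eps^{3/2}).
\]
Thus $R_1\prec h$. For $j\ge2$ we use $A-\check X\prec r\eps$ and $Z-X\prec r\eps$, and then \eqref{ito} with $\E_{j-2}Q_j=0$, to obtain
\[
R_j\prec r^q\eps^{3/2}\le h^{3/2}\sigma_j^{-\frac{q+3}{2(q+1)}},\qquad
\E_{j-2}R_j\prec r^q\eps^2\le h^2\sigma_j^{-\frac{q+2}{q+1}} .
\]
The variables $R_j-\E_{j-2}R_j$ are orthogonal when their indices differ by at least two. Also $h\sum_j\sigma_j^{-1-c}\le C_c\,\sigma_n^{-c}$ for $c>0$, and $\sigma_n=\delta^{q+1}$. Hence
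\[
\E R^2\prec h^2+h^3\sum_j\sigma_j^{-\frac{q+3}{q+1}}+\Bigl(h^2\sum_j\sigma_j^{-\frac{q+2}{q+1}}\Bigr)^2\prec h^2\delta^{-2}.
\]

(c) For the second assertion take
\[
\varphi(s,y):=\sigma^{-\gamma}(L+\xi^2)^{-1/2},\qquad\xi:=y\,\sigma^{-\frac1{q+1}},
\]
with constants $L\ge1$ and $\gamma\in(0,1]$. This function is admissible in (a), with $\omega\asymp\varphi$ and $\tau=\sigma$. Put $\tilde b:=\sigma^{-\frac{q-1}{q+1}}\psi'$, so that $\tilde b\asymp(1+|\xi|)^{q-1}$. A direct computation gives
\[
\frac\sigma\varphi\Bigl(\frac{\varphi''}{2\psi'}-\partial_s\varphi\Bigr)
=\gamma+\frac{2\xi^2-L}{2\tilde b\,(L+\xi^2)^2}-\frac{\xi^2}{(q+1)(L+\xi^2)} .
\]
If $\xi^2\ge L/4$, the last two terms add up to at most $C/L-1/(5q+5)$. We fix $L$ so that this is negative. If $\xi^2\le L/4$, they add up to at most $-cL^{-(q+1)/2}$. So we can choose $\gamma$, independently of $\kappa$, such that the right-hand side is at most $-\gamma$ everywhere.

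Now \eqref{ito} and \eqref{small} give, for large $N$,
\[
\E D_j\varphi\le\Bigl(-\gamma\frac{h_j}{\sigma_j}+\La^{\kappa/2}\frac{h^2}{\sigma_j^2}\Bigr)\E\varphi(s_j,y)+\La^{-2}\le\La^{-2}.
\]
Summing over $j$ yields $\E\varphi(0,Y_n)\le C$. Therefore
\[
P(|Y_n|\le C'\delta)\le C\delta^{\gamma(q+1)}=C\La^{-\gamma(1-\kappa)},
\]
and the choice $\kappa:=\gamma/4$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-main}]
The assertion on $\Phi$ is part of Lemma~\ref{L-flow}.

(a) By Lemma~\ref{L-block}(iii), $\nabla\sum_\alpha\chi_\alpha\pi^{y_\alpha}\prec\La^a\mu/K_{j-1}$, which is negligible. Hence
\begin{equation}\label{high}
\sup_{t\le T}\E\Bigl\|\sum_{j=1}^n\su_j(t)\Bigr\|_H^2\le C\La^{-2}.
\end{equation}

(b) By \eqref{approx}, $e:=U^N-\tilde U$ has mean zero and solves $\partial_te=\Delta(\Psi_N(U^N)-\tilde P)$. Almost surely $e\in L^{m+1}(0,T;V)$ and $\partial_te\in L^{(m+1)/m}(0,T;V^*)$. We may therefore apply the formula for the square of the norm, \cite[Theorem 4.2]{RRW}, to each path, with no martingale part. With $(y,w):=(U^N,\Psi_N(U^N))^\circ\in\Gamma_N$, it gives in both cases
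\begin{equation}\label{energy}
\|e_t\|_H^2=\|e_0\|_H^2+2\int_0^t\!\int_\T(y-Y_n)(P_n-w)\,\dd x\,\dd t' .
\end{equation}
The integrand equals
\[
-(y-Y_n)\bigl(\psi_n(y)-\psi_n(Y_n)\bigr)-(y-Y_n)R+(y-Y_n)\bigl(\psi_n(y)-w\bigr).
\]
By \eqref{symb}, the first term is at most $-3c\,\delta^{q-1}|y-Y_n|^2$ for some $c>0$. The second is at most $c\,\delta^{q-1}|y-Y_n|^2+C\delta^{1-q}R^2$.

By \eqref{graph}, the third term vanishes unless $|y|\le\delta$, and is then at most $C\delta^q|y-Y_n|$. Take $C'$ large. If $|Y_n|>C'\delta$, this bound is at most $c\,\delta^{q-1}|y-Y_n|^2$. Otherwise it is at most $C\delta^{q+1}$. Altogether,
\[
(y-Y_n)(P_n-w)\le-c\,\delta^{q-1}|y-Y_n|^2+C\delta^{1-q}R^2+C\delta^{q+1}1_{\{|Y_n|\le C'\delta\}} .
\]
Recall that $\delta^{q+1}=\La^{\kappa-1}$ and $e_0=-\sum_j\su_j(0)$. So Lemma~\ref{L-res}, \eqref{high} and \eqref{energy} imply
\begin{equation}\label{final}
\E\sup_{t\le T}\|e_t\|_H^2+\delta^{q-1}\,\E\int_0^T\!\int_\T|y-Y_n|^2\,\dd x\,\dd t\le C\La^{-1-\kappa/2}.
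\end{equation}
Using \eqref{approx} and \eqref{high} once more, we arrive at
\begin{equation}\label{expansion}
\sup_{t\le T}\E\|U^N_t-\bar U^N_t-\theta\,\Xi^N_t\|_H^2\le C\theta^2\La^{-\kappa/2}.
\end{equation}

(c) Let $\mathscr S_N(t,t')$ be the evolution family of $\Delta(f_N'(\bar U^N)\,\cdot\,)$, and let $\mathscr S(t,t')$ be that of $\Delta(f'(\bar U)\,\cdot\,)$. Parabolic smoothing from $H^{-3/2}$ to $H^{-1}$ gives
\[
\|\mathscr S_N(t,t')e_k\|_H^2\le C(t-t')^{-1/2}(1+|k|)^{-3},
\]
and the same bound holds for $\mathscr S$. For fixed $k$, $\mathscr S_N(t,t')e_k\to\mathscr S(t,t')e_k$ in $H$, uniformly in $t'\le t\le T$. By It\^o's isometry, $\sup_t\E\|\Xi^N_t-\Xi_t\|_H^2\to0$.

Since $\bar U^N\to\bar U$, \eqref{expansion} gives the first limit in the theorem. Since $\E\,\Xi^N=0$, it also gives $\sup_t\|\E U^N_t-\bar U^N_t\|_H=o(\theta)$, and the second limit follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-local}]
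Fix $z$, and let $\psi^\infty:=\lim\psi^N$. Let $\mathsf Y$ solve
\[
\dd\mathsf Y_\tau=\partial_y\psi^\infty(1-\tau,\mathsf Y_\tau)^{-1/2}\dd\beta_\tau,\qquad\mathsf Y_0=\lim_{N\to\infty}Y_{-1}(z).
\]
On $[0,1-s']$, for any $s'>0$, the coefficient is smooth and bounded. Its square is at most $C(1-\tau)^{-(q-1)/(q+1)}$, so $\mathsf Y_1$ exists.

For $s_j\ge s'$, Lemma~\ref{L-incr} gives $Z_j\prec h^{1/2}$ and
\[
\E_{j-1}Z_j^2=h_j/\psi_j'(Y_{j-1})+O_\prec(h^{3/2}).
\]
Martingales with vanishing jumps, whose brackets converge in this way to those of a well-posed martingale problem, converge in law to its solution \cite[Theorem 7.4.1]{EK}. So $Y_j(z)$, indexed by $\tau=s_0-s_j$, converges in law to $\mathsf Y$ on $[0,1-s']$. By \eqref{size}, $\E|Y_n-Y_j|^2\le C\sigma_j^{2/(q+1)}$. Letting $s'\to0$ shows that $Y_n(z)\to\mathsf Y_1$ in law.

By \eqref{final}, $y-Y_n\to0$ in $L^2([0,T]\times\T\times\Omega)$. In Case I we have $y=U^N$ and $\mathsf Y=\mathsf X^{\bar U(z)}$, so the claim follows. In Case II we have $|U^N-\psi^N(0,y)|\le C\delta^q$ by \eqref{graph}. Moreover, It\^o's formula and \eqref{1.2} show that $\psi^\infty(1-\tau,\mathsf Y_\tau)=\mathsf X^{\bar U(z)}_\tau$. So the claim follows again.
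\end{proof}

\section{Porous medium and fast diffusion equations with noise of fixed strength}\label{S3}

We now remove the factor $\theta$ and consider
\begin{equation}\label{fixed}
\dd u^N_t=\Delta\Psi(u^N_t)\,\dd t+\dd W^N_t
\end{equation}
with a fixed nonlinearity that satisfies the following condition.
\begin{enumerate}
\item[\bf(B)] $\Psi$ is continuous, nondecreasing, and smooth outside a bounded interval. There are $m,\alpha_+,\alpha_->0$ such that, as $u\to\pm\infty$,
\[
|u|^{1-m}\Psi'(u)\to m\alpha_\pm,\qquad\Psi^{(k)}(u)=O(|u|^{m-k})\quad(k\ge0).
\]
\end{enumerate}

\begin{exa}
Every finite sum $\sum_i\alpha_i\operatorname{sign}(u)|u|^{r_i}$ with $\alpha_i,r_i>0$ satisfies {\bf(B)} with $m=\max r_i$. The nonlinearity $\alpha_+(u-1)^+-\alpha_-(u+1)^-$ of the two-phase Stefan problem, which vanishes on an interval, satisfies {\bf(B)} with $m=1$.
\end{exa}

Let $\Phi$ be the flow starting at $\Psi_\infty(u):=\alpha_+(u^+)^m-\alpha_-(u^-)^m$. Put
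\[
f:=\Phi_1,\qquad\nu:=f'(0)>0,\qquad A_N:=\Bigl(\frac{\log N}{4\pi}\Bigr)^{\frac1{m+1}},\qquad\nu_N:=\nu A_N^{m-1}.
\]

\begin{thm}\label{T-fixed}
Assume {\bf(B)}.
\begin{enumerate}
\item[(i)] If $u^N_0=0$, then the finite-dimensional distributions of the $H$-valued process $(\sqrt{\nu_N}\,u^N_{t/\nu_N})_{t\ge0}$ converge to those of the solution of
\[
\dd\Xi=\Delta\Xi\,\dd t+\dd W,\qquad\Xi_0=0 .
\]
\item[(ii)] If $u^N_0=A_NU_0$ with $U_0\in C^\infty(\T)$, then $U^N_t:=A_N^{-1}u^N_{tA_N^{1-m}}$ converges in $L^2(\Omega;H)$, locally uniformly in $t$, to the solution of $\partial_t\bar U=\Delta f(\bar U)$, $\bar U_0=U_0$. Its fluctuations converge in law to the process $\Xi$ of Theorem~\ref{T-main}, in the sense of finite-dimensional distributions, and its one-point laws are given by Proposition~\ref{P-local}.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\Psi_N(u):=A_N^{-m}\Psi(A_Nu)$. By {\bf(B)}, conditions {\bf(A1)} and {\bf(A2)} hold with the above $\Psi_\infty$. Since $A_N^{-(m+1)/2}=\theta$, Brownian scaling shows that $U^N$ solves \eqref{eq} with another cylindrical Brownian motion. This proves (ii).

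Let $U_0=0$. By uniqueness the law of $U^N$ is invariant under translations of $\T$, so $\E U^N_t$ is constant in space. Its spatial mean is zero, hence $\E U^N_t=0$. Also $\bar U=0$. Theorem~\ref{T-main} thus shows that
\[
\theta^{-1}U^N_t=A_N^{(m-1)/2}\,u^N_{tA_N^{1-m}}
\]
converges to the solution $\Xi'$ of $\dd\Xi'=\nu\Delta\Xi'\dd t+\dd W$, $\Xi'_0=0$. Finally, $\sqrt\nu\,\Xi'_{t/\nu}$ has the law of $\Xi_t$ as a process, which gives (i).
\end{proof}

\paragraph{Remark 3.1.} (1) The field $v(t,x):=u^N(t/N^2,x/N)$ solves \eqref{1.1} on the torus of side $2\pi N$, with the noise cut off at frequency one. So Theorem~\ref{T-fixed} describes the large-scale behaviour of one fixed equation: distances of order $N$ are reached at times of order $N^2(\log N)^{-(m-1)/(m+1)}$. The typical size of the field is then $(\log N)^{1/(m+1)}$.

(2) By uniqueness, the flow is self-similar: $\Phi_s(y)=s^{m/(m+1)}f(ys^{-1/(m+1)})$. Hence $f$ solves
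\begin{equation}\label{profile}
(m+1)f''=2f'\,(mf-yf').
\end{equation}
Let $\alpha_\pm=1$ and $m\ge1$. Then $f$ is odd, so $f(y)=\sqrt\nu\,\phi(\sqrt\nu\,y)$, where $\phi$ solves \eqref{profile} with $\phi(0)=0$ and $\phi'(0)=1$. Thus
\[
\nu=\Bigl(\lim_{y\to\infty}y^{-m}\phi(y)\Bigr)^{-2/(m+1)} .
\]
Passing to inverse functions shows that the constant for the exponent $1/m$ is $1/\nu$.

(3) If $m=1$, no rescaling is needed. For instance, the solutions of the two-phase Stefan problem with white noise converge to a linear stochastic heat equation, whose diffusivity $\nu$ depends only on $\alpha_+$ and $\alpha_-$.

\section{Appendix: the logarithmic diffusion flow}

Here we prove Lemma~\ref{L-flow}. We use the following standard facts about
\begin{equation}\label{log}
\partial_sa=\tfrac12(\log a)''
\end{equation}
from \cite[Chapters IV and V]{LSU}. On a bounded rectangle, the Dirichlet problem with positive Lipschitz data has a solution, which obeys the comparison principle. If a solution lies between two positive constants on a cylinder, then all its derivatives are bounded on any smaller cylinder in terms of these constants. The same holds up to the initial time if the initial values are bounded in every $C^k$.

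\begin{proof}[Proof of Lemma \ref{L-flow}]
(a) \emph{The initial value.} In both cases, over the set $\{|y|\ge C\La^{-1/(q+1)}\}$ the curve $\Gamma_N$ is the graph of a function $g$ satisfying the bounds in {\bf(A1)} with $q$ in place of $m$. In Case II this follows by differentiating the inverse function, since $m/(m+1)=1/(q+1)$. For large $N$ this set contains $\{|y|\ge\delta/2\}$.

Let $0\le\chi\le1$ be smooth, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $(-1,1)$. Define $\psi(0,\cdot)$ by $\psi(0,\delta)=g(\delta)$ and
\[
\psi'(0,y)=\chi(y/\delta)g'(y)+c_N\delta^{q-1}\bigl(1-\chi(y/\delta)\bigr),
\]
where $c_N$ is chosen so that $\psi(0,-\delta)=g(-\delta)$. The integral of the last term then lies between $g(\delta/2)-g(-\delta/2)$ and $g(\delta)-g(-\delta)$, so $c_N\asymp1$. Thus $\psi(0,\cdot)$ satisfies \eqref{symb} with $i=0$, and \eqref{graph} holds by monotonicity.

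(b) \emph{Barriers.} Let $\phi$ be the odd solution of
\[
(q+1)\phi''=2\phi'w,\qquad w:=q\phi-y\phi',\qquad\phi(0)=0,\quad\phi'(0)=1 .
\]
We claim that it exists on $\R$ and that $\phi'\asymp(1+|y|)^{q-1}$. If $q=1$, then $\phi(y)=y$. Let $q>1$ and $y>0$. Then $\phi'>0$ and
\[
w'=\phi'\Bigl(q-1-\frac{2yw}{q+1}\Bigr),\qquad w(0)=0 .
\]
So $w>0$, and consequently $\phi'\ge1$ and $y\phi'\le q\phi$. This excludes blow-up. The equation for $w$ also shows that $w$ is bounded. Since $\phi\ge y$, the function $(\log(\phi/y^q))'=-w/(y\phi)$ is integrable at infinity. Hence $\phi/y^q$ has a positive limit, and $y\phi'=q\phi-w$ proves the claim.

The function $a^*(s,y):=s^{\frac{q-1}{q+1}}\phi'(ys^{-\frac1{q+1}})$ solves \eqref{log} and is comparable with $(|y|+s^{1/(q+1)})^{q-1}$. For each $\lambda>0$, the function
\[
a^\lambda(s,y):=\lambda\,a^*(s/\lambda+\delta^{q+1},y)
\]
also solves \eqref{log}.

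(c) \emph{Existence and estimates.} Solve \eqref{log} on $[0,2]\times[-L,L]$ with the values $\psi'(0,y)$ on the parabolic boundary. There are constants $\lambda_\pm>0$, independent of $N$ and $\kappa$, such that for large $L$ these data lie between $a^{\lambda_-}$ and $a^{\lambda_+}$. By comparison, $a\asymp r^{q-1}$.

Given $(s_*,y_*)$, put $\rho:=r(s_*,y_*)$. The function
\[
(\tau,\xi)\mapsto\rho^{1-q}a(s_*+\rho^{q+1}\tau,\;y_*+\rho\xi)
\]
solves \eqref{log}. On a backward cylinder of fixed small size, intersected with $\{s\ge0\}$, we have $r\asymp\rho$. So this function lies between two positive constants there. If the cylinder meets $\{s=0\}$, the initial values are bounded in every $C^k$ by (a). Hence, away from $y=\pm L$,
\[
|\partial_s^i\partial_y^ka|\le C_{i,k}\,r^{q-1-k-i(q+1)} .
\]
Letting $L\to\infty$ along a subsequence gives a solution on $[0,2]\times\R$ with these bounds. Define
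\[
\psi(s,y):=\psi(0,y)+\frac12\int_0^s(\log a)'(s',y)\,\dd s' .
\]
Then $\psi'=a$, and $\psi$ solves \eqref{1.2}. Since $|\partial_s\psi|\le C/r$, we have
\begin{equation}\label{cont}
|\psi(s,y)-\psi(0,y)|\le C\min\{s/|y|,\;s^{q/(q+1)}\}.
\end{equation}
This completes the proof of \eqref{symb}.

(d) \emph{Uniqueness.} Let $\Phi$ and $\tilde\Phi$ be flows with the same initial value, and let $\eta>0$. If $\Phi-\tilde\Phi-\eta s$ were positive somewhere, it would attain a positive maximum at a point with $s>0$. At that point $\Phi'=\tilde\Phi'$ and $\Phi''\le\tilde\Phi''$, so $\partial_s(\Phi-\tilde\Phi)\le0$. But maximality gives $\partial_s(\Phi-\tilde\Phi)\ge\eta$, a contradiction. Letting $\eta\to0$ and using symmetry, we get $\Phi=\tilde\Phi$.

(e) \emph{Convergence.} By {\bf(A2)}, \eqref{graph} and monotonicity, $\psi^N(0,\cdot)$ converges locally uniformly to $\Psi_\infty$ in Case I and to $\Psi_\infty^{-1}$ in Case II. By \eqref{symb} and \eqref{cont}, every subsequence of $(\psi^N)$ has a further subsequence that converges, in the sense stated in the lemma, to a flow $\psi^\infty$ with this initial value.

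In Case II let $\Phi_s$ be the inverse of $\psi^\infty(s,\cdot)$. Differentiating $\psi^\infty(s,\Phi_s(u))=u$ gives
\[
\partial_s\Phi_s=-\frac{\partial_y^2\psi^\infty}{2(\partial_y\psi^\infty)^2}(s,\Phi_s)=\frac{\Phi_s''}{2\Phi_s'} .
\]
By \eqref{symb}, this is $O(|\Phi_s(u)|^{-q})$, which tends to zero as $|u|\to\infty$, uniformly in $s$. So $\Phi$ is a flow starting at $\Psi_\infty$. In both cases (d) shows that the whole sequence converges.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGK} N.V. Antonov, A.A. Babakin, N.M. Gulitskiy and P.I. Kakin, \emph{Field theoretic renormalization group in an infinite-dimensional model of random surface growth in random environment,} arXiv:2407.13783.

\bibitem{AV} N.V. Antonov and A.N. Vasil'ev, \emph{The quantum-field renormalization group in the problem of a growing phase boundary,} JETP 81(1995), 485--489.

\bibitem{ABK} S. Armstrong, A. Bou-Rabee and T. Kuusi, \emph{Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift,} arXiv:2404.01115.

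\bibitem{B} M. Bernard, \emph{Fluctuations and multifractality in stochastic models of interface growth and population dynamics,} arXiv:2609.34468.

\bibitem{CKM} G. Cannizzaro, T. Klose and Q. Moulard, \emph{Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension,} arXiv:2601.05945.

\bibitem{CMT} G. Cannizzaro, Q. Moulard and F. Toninelli, \emph{Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension,} arXiv:2501.00344.

\bibitem{CMOW} G. Chatzigeorgiou, P. Morfe, F. Otto and L. Wang, \emph{The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off,} arXiv:2212.14244.

\bibitem{DGG} K. Dareiotis, M. Gerencs\'er and B. Gess, \emph{Porous media equations with multiplicative space-time white noise,} Ann. Inst. H. Poincar\'e Probab. Statist. 57(2021), 2354--2371.

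\bibitem{DG} A. D\'iaz-Guilera, \emph{Dynamic renormalization group approach to self-organized critical phenomena,} Europhys. Lett. 26(1994), 177--182.

\bibitem{DuGu} A. Dunlap and Y. Gu, \emph{A forward-backward SDE from the 2D nonlinear stochastic heat equation,} Ann. Probab. 50(2022), 1204--1253.

\bibitem{EK} S.N. Ethier and T.G. Kurtz, \emph{Markov Processes: Characterization and Convergence,} New York: Wiley, 1986.

\bibitem{H} M. Hairer, \emph{A theory of regularity structures,} Invent. Math. 198(2014), 269--504.

\bibitem{KR} N.V. Krylov and B.L. Rozovskii, \emph{Stochastic evolution equations,} J. Soviet Math. 16(1981), 1233--1277.

\bibitem{LSU} O.A. Ladyzhenskaya, V.A. Solonnikov and N.N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type,} Providence: Amer. Math. Soc., 1968.

\bibitem{OW} F. Otto and H. Weber, \emph{Quasilinear SPDEs via rough paths,} Arch. Ration. Mech. Anal. 232(2019), 873--950.

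\bibitem{P} S.I. Pavlik, \emph{Scaling for a growing phase boundary with nonlinear diffusion,} JETP 79(1994), 303--306.

\bibitem{RRW} J. Ren, M. R\"ockner and F.-Y. Wang, \emph{Stochastic generalized porous media and fast diffusion equations,} J. Diff. Equat. 238(2007), 118--152.

\end{thebibliography}
\end{document}
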